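\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\pv}[1]{\mathbf{#1}}
\newcommand{\LH}{\mathbb L\mathbf H}
\newcommand{\LG}{\mathbb L\mathbf G}
\newcommand{\malce}{\mathbin{\textup{\textcircled{\scriptsize m}}}}
\newcommand{\inv}{^{-1}}
\newcommand{\X}{\mathcal X}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\title[Two-sided complexity is computable]{Two-sided complexity of finite semigroups is computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an algorithm that computes the two-sided complexity of a finite
semigroup, which counts the alternations between aperiodic and locally
group extensions needed to build it. This settles the decision problem
for a hierarchy of Rhodes and Steinberg. More generally, every level of
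the hierarchy has computable pointlike sets. We also show that one can
decide whether the accepting runs of an automaton can be selected within
a given level.
\end{abstract}
\maketitle

\section{Introduction}

Every finite semigroup can be built from groups and aperiodic
semigroups. Since the 1960s, a central problem has been to determine how
many alternations between the two a given semigroup requires~\cite{KR}.
The one-sided version of this problem is based on the wreath product;
see~\cite[Chapter~4]{qtheory} and, for recent work,~\cite{MRS}. The
two-sided version grew out of the decomposition theory of Rhodes, Tilson
and Weil~\cite{RT,RW}. Rhodes and Steinberg developed the resulting
\emph{two-sided complexity} in~\cite[Chapter~5]{qtheory}. They obtained
upper and lower bounds, but left open whether it can be computed. We show
that it can.

We begin with the definitions. Semigroups are finite unless they are free
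or free profinite, or are subsemigroups of these. For a pseudovariety
$\pv U$, a \emph{$\pv U$-morphism} is a homomorphism under which every
non-empty preimage of an idempotent belongs to $\pv U$. The Mal'cev
product $\pv U\malce\pv V$ is generated by the semigroups having a
$\pv U$-morphism to a member of $\pv V$. Write $\pv A$ and $\pv G$ for the
pseudovarieties of aperiodic semigroups and of groups. For a pseudovariety
of groups $\pv H$, let $\LH$ consist of the semigroups $S$ with
$eSe\in\pv H$ for every idempotent $e$. In Mal'cev form, the two-sided
complexity hierarchy is
\[
\pv K_0=\pv A,\qquad \pv K_{n+1}=\pv A\malce(\LG\malce\pv K_n).
\]
Every finite semigroup belongs to some $\pv K_n$~\cite{qtheory}, and the
least such $n$ is its two-sided complexity.

The hierarchy alternates between closure under group extensions and
closure under $\pv A\malce(-)$. These are the two hypotheses under which
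Rhodes and Steinberg~\cite{RS} proved that the closed subgroups of a free
pro-$\pv V$ monoid are projective, and that its finite subsemigroups are
completely regular. To decide membership one must also know which
profinite words become equal in the free pro-$\pv V$ object. Pointlike
sets record this. Let $\pi\colon A^+\to S$ be an onto homomorphism. A
non-empty set $X\subseteq S$ is \emph{$\pv V$-pointlike} if for each
homomorphism $\eta\colon A^+\to N\in\pv V$ there is $n\in N$ with
$X\subseteq\pi(\eta\inv(n))$. This does not depend on $\pi$, and
$S\in\pv V$ if and only if all its $\pv V$-pointlike sets are singletons.

\begin{Thm}\label{main}
Let $\pv H_1,\dots,\pv H_n$ be non-trivial extension-closed
pseudovarieties of groups with computable pointlike sets. Put
\[
\pv W_0=\pv A,\qquad \pv V_i=\LH_i\malce\pv W_{i-1},\qquad
\pv W_i=\pv A\malce\pv V_i .
\]
Then each $\pv V_i$ and each $\pv W_i$ has computable pointlike sets. The
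algorithm is uniform in $n$ and in the algorithms for the $\pv H_i$.
\end{Thm}

The method also solves a selection problem. Let $N^I$ denote $N$ with a
new identity adjoined. A \emph{$\pv W$-selector} for a non-deterministic
finite automaton with state set $Q$ consists of a homomorphism
$\eta\colon A^+\to N\in\pv W$ recognizing the accepted non-empty words and
a map $\lambda\colon N^I\times N^I\to Q$ with the following property. For
each accepted non-empty word $a_1\cdots a_r$, the states
\[
\lambda\bigl(\eta(a_1\cdots a_i),\eta(a_{i+1}\cdots a_r)\bigr),
\qquad 0\le i\le r,
\]
form an accepting run. For $\pv W=\pv A$ this asks for runs definable in
first-order logic, a form of the uniformization problem (cf.~\cite{LMS}).

\begin{Thm}\label{select}
With $\pv W_n$ as in Theorem~\ref{main}, it is decidable whether a
non-deterministic finite automaton has a $\pv W_n$-selector.
\end{Thm}

Ash~\cite{Ash} proved that $\pv G$ has computable pointlike sets. Taking
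every $\pv H_i$ to be $\pv G$, we may therefore test membership in
$\pv K_0,\pv K_1,\dots$ in turn.

\begin{Cor}\label{complexity}
The two-sided complexity of a finite semigroup is computable.
\end{Cor}

By the correspondence between pointlike pairs and
separation~\cite{Almeida}, one can also decide whether two regular
languages are separated by a language of two-sided complexity at most $n$.
Theorem~\ref{main} applies as well when some of the $\pv H_i$ are
pseudovarieties of all $p$-groups~\cite{SteGraphs}.

The case $n=0$ of Theorem~\ref{main} is Henckell's
theorem~\cite{Henckell}. The closest later results are the computation of
pointlike sets for $\LG$, which follows from Steinberg's delay
theorem~\cite{SteDelay}; for semigroups with subgroups in a decidable
pseudovariety, by van Gool and Steinberg~\cite{vGS}; and for
$\pv A\malce\pv G$, by Place and Zeitoun~\cite{PZclosure}. As far as we
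know, decidability was open even for $\pv K_1$. Our results do not address
one-sided complexity, nor the variant in which consecutive group factors
of a block product are counted separately.

Mal'cev products do not preserve decidability in general~\cite{AS}, so an
induction needs a stronger hypothesis. Ours concerns semigroups equipped
with a completely arbitrary ``iteration'' operation. Because the operation
is arbitrary, the entire algorithm for one level can serve as the
iteration in an instance of the problem one level down.

Section~2 sets up this hypothesis and verifies it for $\pv A$. Section~3
treats a single iteration over $\LH$. The two sections after that prove
Theorems~\ref{main} and~\ref{select}, and the last gives an application to
Mal'cev products.

\section{Parsing regular languages}

A \emph{$\pv V$-language} is a subset of $A^+$ recognized by a member of
$\pv V$. A \emph{code} is a subset of $A^+$ that freely generates a
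subsemigroup. A product of languages is \emph{unambiguous} if each of its
words factors in only one way. We write $P(M)$ for the semigroup of all
subsets of $M$ and $n^\omega$ for the idempotent power of $n$. We call $n$
\emph{aperiodic} if $n^\omega n=n^\omega$. Subsemigroups may be empty. The
following facts are standard~\cite{qtheory}.

\begin{itemize}
\item[(F1)] The members of $\pv U\malce\pv V$ are the quotients of the
semigroups having a $\pv U$-morphism onto a member of $\pv V$.
\item[(F2)] Let $\pv U$ be $\pv A$, or $\LH$ with $\pv H$
extension-closed. Under a $\pv U$-morphism, the preimage of a subsemigroup
in $\pv U$ is in $\pv U$. Consequently
$\pv U\malce(\pv U\malce\pv V)=\pv U\malce\pv V$.
\item[(F3)] If $\pv A\malce\pv W=\pv W$, then the $\pv W$-languages
include the finite ones and are closed under
concatenation~\cite{Straubing}. (This also follows from the
Henckell--Sch\"utzenberger expansion used in~\cite{RS}.)
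\end{itemize}

Call a subset $B$ of a semigroup $M$ \emph{basic} if it is a singleton or
a subgroup. Let $G_B$ be the unique maximal subgroup of the subsemigroup
$\langle B\rangle$. An \emph{iteration} on $M$ is any map
$B\mapsto B^\sharp$ from basic sets to elements of $M$; no axioms are
imposed. A subsemigroup $T\le M$ is \emph{saturated} if
$G_BB^\sharp G_B\subseteq T$ for every basic $B\subseteq T$.

Let $Z$ be a subsemigroup of $N\times M$. Its \emph{fibers} are the sets
$Z(n)=\{m\mid (n,m)\in Z\}$, and we put $Z(U)=\bigcup_{n\in U}Z(n)$ for
$U\subseteq N$. Each element of $G_B$ is a product of arbitrarily many
elements of $B$. Hence
\begin{equation}\label{flank}
B\subseteq Z(n)\text{ with $B$ basic and $n$ aperiodic}
\quad\Longrightarrow\quad G_B\subseteq Z(n^\omega).
\end{equation}
We say that $Z$ is \emph{stable} if the hypothesis of \eqref{flank} always
implies $G_BB^\sharp G_B\subseteq Z(n^\omega)$.

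\begin{Lemma}\label{stable}
Let $Z\le N\times M$ be stable.
\begin{enumerate}
\item If $U\le N$ is aperiodic, then $Z(U)$ is saturated.
\item The inverse image of $Z$ along a homomorphism $N'\to N$ is stable.
\item The direct image of $Z$ along an $\pv A$-morphism
$\varphi\colon N\to N'$ is stable.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $B\subseteq Z(U)$ be basic. We claim that $B\subseteq Z(u)$ for some
$u\in U$. This is clear for a singleton. If $B$ is a group, then some
subgroup of the semigroup $Z\cap(U\times B)$ projects onto $B$, and its
projection to $U$ is trivial. This proves the claim. Thus
$G_BB^\sharp G_B\subseteq Z(u^\omega)$, which gives (1).

Part (2) is immediate. For (3), let $n'\in N'$ be aperiodic and let
$B\subseteq Z(\varphi\inv(n'))$ be basic. By (F2), the argument above
applies to $U=\varphi\inv\langle n'\rangle$. The resulting element $u$
satisfies $\varphi(u^\omega)=(n')^\omega$.
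\end{proof}

An \emph{instance} is a triple $(M,\sharp,\alpha)$, where $\sharp$ is an
iteration on $M$ and $\alpha\colon A\to M$ is a map from a finite
alphabet. Suppose that $\pv A\malce\pv W=\pv W$. We define inductively a
relation $L\vdash m$ between $\pv W$-languages and elements of $M$. For
$Y\subseteq M$, the notation $L\Vdash Y$ means that $L$ is a finite,
possibly empty, union of languages $L_i$ with $L_i\vdash m_i$ for some
$m_i\in Y$. The rules are:
\begin{itemize}
\item[(P1)] $\{a\}\vdash\alpha(a)$ for $a\in A$.
\item[(P2)] If $L\vdash m$ and $L'\subseteq L$ is a $\pv W$-language, then
$L'\vdash m$.
\item[(P3)] If $L\vdash m$, $L'\vdash m'$ and $LL'$ is unambiguous, then
$LL'\vdash mm'$.
\item[(P4)] If $K$ is a code, $K^+$ is a $\pv W$-language and $K\Vdash B$
with $B$ basic, then $K^+\vdash B^\sharp$.
\end{itemize}
We add the subscript $\pv W$ when needed. By (P2), the union in the
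definition of $\Vdash$ can be taken to be disjoint. The analogues of (P2)
and (P3) hold for $\Vdash$. Derivations resemble Simon's factorization
forests~\cite{Simon} and Colcombet's computations in stabilization
monoids~\cite{Colcombet}, with a definability requirement at every node.

A \emph{$\pv W$-solution} of the instance is a set $T\subseteq M$ such
that:
\begin{itemize}
\item[(S1)] $A^+\Vdash_{\pv W}T$;
\item[(S2)] $T\subseteq Z(N)$ whenever $N\in\pv W$ and $Z\le N\times M$ is
stable with $\alpha(A)\subseteq Z(N)$.
\end{itemize}
Call $\pv W$ \emph{effective} if some algorithm produces a
$\pv W$-solution of every instance. This is our induction hypothesis.

The proof of the next lemma follows a scheme of Wilke~\cite{Wilke}, which
was adapted to aperiodic pointlike sets in~\cite{PZfo,vGSmerge}.

\begin{Lemma}\label{aperiodic}
Let $T\le M$ be saturated and let $K$ be a code such that $K^+$ is a
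$\pv W$-language. If $K\Vdash T$, then $K^+\Vdash T$.
\end{Lemma}
\begin{proof}
We use induction on $|T|$, and then on the size of a set $Y\subseteq T$
with $K\Vdash Y$. We may assume that $Y\ne\emptyset$.

Suppose that $Y=\{y\}$, and choose $t$ with $y^t$ idempotent. Since
$K^+=K\cup\dots\cup K^{2t}\cup K^tK^+K^t$, with unambiguous products,
\begin{equation}\label{unary}
K^+\Vdash\langle y\rangle\cup\{y^tY^\sharp y^t\}\subseteq T.
\end{equation}

Suppose next that $yT=T=Ty$ for all $y\in Y$. Then $H=\langle Y\rangle$ is
cancellative, and hence a group. From $K^+=K\cup K^2\cup KK^+K$ we get
$K^+\Vdash H\cup HH^\sharp H\subseteq T$.

In the remaining case $|Y|\ge2$ and, by left-right symmetry, we may assume
that $Ty\ne T$ for some $y\in Y$. The left ideal $Ty$ is saturated.
Indeed, if $B\subseteq Ty$ is basic, then
$G_BB^\sharp G_B=(G_BB^\sharp G_B)G_B\subseteq T\cdot Ty\subseteq Ty$.

Partition $K$ into $K_0\Vdash\{y\}$ and $K_1\Vdash Y\setminus\{y\}$. By
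(F3), $K_i^+=K^+\setminus K^*K_{1-i}K^*$ is a $\pv W$-language. So
$K_1^+\Vdash T$ by induction, and \eqref{unary} applies to $K_0$. It
follows that the code $R=K_1^+K_0^+$ satisfies $R\Vdash Ty$. As
$R^+=K_1K^*K_0$ is a $\pv W$-language, induction gives $R^+\Vdash Ty$.
Finally, $K^*$ is the unambiguous product $K_0^*R^*K_1^*$, and so
$K^+\Vdash T$.
\end{proof}

\begin{Cor}\label{base}
The pseudovariety $\pv A$ is effective.
\end{Cor}
\begin{proof}
Let $T$ be the least saturated subsemigroup containing $\alpha(A)$. Then
(S1) is Lemma~\ref{aperiodic} with $K=A$, and (S2) follows from
Lemma~\ref{stable}(1).
\end{proof}

\section{Iteration over local groups}

Throughout this section, $\pv H$ is a non-trivial extension-closed
pseudovariety of groups with computable pointlike sets. Also, $\pv V$
satisfies $\LH\malce\pv V=\pv V$, and $\pv W'=\pv A\malce\pv V$. We first
record two closure properties. The first is well known~\cite{PST}.

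\begin{Lemma}\label{closure}
\leavevmode
\begin{enumerate}
\item An unambiguous product $L_1L_2$ of $\pv V$-languages is a
$\pv V$-language.
\item Let a code $K$ be the disjoint union of finitely many, possibly
empty, $\pv V$-languages $K_c$ with $c\in C$, and suppose that $K^+$ is a
$\pv V$-language. Let $\kappa\colon K^+\to C^+$ be the homomorphism
sending $K_c$ to $c$. Then $\kappa\inv(L)$ is a $\pv V$-language for every
$\LH$-language $L\subseteq C^+$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\theta\colon A^+\to V\in\pv V$ recognize the given $\pv V$-languages,
and let $\sigma$ be the syntactic homomorphism of the language in
question. Let $F$ be the preimage under $\theta$ of an idempotent. It
suffices to show that $\sigma(F)\in\LH$, for then the image of
$(\sigma,\theta)$ has an $\LH$-morphism to $V$. So fix $x\in F$ with
$\sigma(x)$ idempotent. We must show that $\sigma(xFx)\in\pv H$.

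(1) Suppose that $uxzxv=w_1w_2$ with $z\in F$, $u,v\in A^*$ and
$w_i\in L_i$. If $z=z'z''$ and $w_1=uxz'$, then
$(uxz')(z''zxv)=(uxzz')(z''xv)$ contradicts unambiguity. So $z$ lies
inside $w_1$ or $w_2$, and can be replaced by any word of $F$. Hence
$\sigma(xFx)$ is trivial.

(2) Let $\delta\colon K^+\to S$ be $\kappa$ followed by a homomorphism to
some $S\in\LH$ recognizing $L$. Choose $t$ such that all $t$-th powers in
$S$ are idempotent. Put $D=x^{t+1}Fx^{t+1}$. This is a subsemigroup of
$A^+$ with $\sigma(D)=\sigma(xFx)$.

Call a factorization $x=x'x''$ \emph{good} if $x''yx'\in K^+$ for all
$y\in F\cup\{1\}$. Given a good factorization and
$z=x^{t+1}yx^{t+1}\in D$, put
\[
\tilde z=(x''x')^t\,(x''yx')\,(x''x')^{t+1}\in K^+ .
\]
Then $x'\tilde z=zx'$. So $z\mapsto\delta(\tilde z)$ is a homomorphism
from $D$ to the group $eSe\in\pv H$, where $e=\delta(x''x')^t$. It is
enough to show that these finitely many homomorphisms together determine
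$\sigma(z)=\sigma(xzxx)$. That is, for $u,v\in A^*$, they should determine
whether $uxzxxv\in\kappa\inv(L)$.

This word has the same image under $\theta$ as $uxxxv$, so we may assume
that $uxxxv\in K^+$. Suppose that the middle $x$ lies inside a single code
word. Replacing it by $zx\in F$ leaves that code word in the same $K_c$,
so the answer does not depend on $z$.

Otherwise $x=x'x''$ with $uxx',x''xv\in K^+$. For $y\in F\cup\{1\}$,
consider the word $uxx'\cdot x''yx'\cdot x''xv$. Applying $\theta$ shows
that each of the two dots splits it into two words of $K^+$. Since $K$ is
a code, $x''yx'\in K^+$. So the factorization is good. Now
$uxzxxv=uxx'\cdot\tilde z\cdot x''xv$, and the answer depends only on
$\delta(\tilde z)$.
\end{proof}

Call regular languages $L_1,\dots,L_r\subseteq E^*$ \emph{inseparable} if
$\bigcap_i\gamma(L_i)\ne\emptyset$ for every homomorphism
$\gamma\colon E^*\to G\in\pv H$. This property is
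decidable~\cite{Almeida}. Indeed, if $\mu$ maps $E^*$ onto a finite monoid
and recognizes each $L_i$, then it holds exactly when some
$\pv H$-pointlike set meets every $\mu(L_i)$.

Fix an instance $(M,\sharp,\alpha)$ and let $\X\subseteq P(M)$. Say that a
language is \emph{covered by $\X$} if it is a finite union of
$\pv V$-languages $L_i$ with $L_i\Vdash_{\pv W'}X_i$ for some $X_i\in\X$.
Thus the pieces must be recognized in $\pv V$, although they are parsed
using the larger pseudovariety $\pv W'$.

The next proposition supplies the iteration that we shall pass down a
level. Its fixed point computation is modeled on the treatment of group
languages in~\cite{PZclosure}. Its use of long blocks comes from the delay
theorem (cf.~\cite{SteDelay}).

\begin{Prop}\label{key}
From $(M,\sharp)$ and $\X\subseteq P(M)$ one can compute a family
$\X^\natural\subseteq P(M)$ with the following properties.
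\begin{enumerate}
\item Let $V\in\LH$ and let $Z\le V\times M$ be stable. If each member of
$\X$ is contained in a fiber of $Z$, then so is each member of
$\X^\natural$.
\item Let $K$ be a code such that $K^+$ is a $\pv V$-language. If $K$ is
covered by $\X$, then $K^+$ is covered by $\X^\natural$.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $\emptyset^\natural=\emptyset$, and assume from now on that
$\X\ne\emptyset$. Let $\Sigma$ be an alphabet in bijection with $\X$, and
let $\beta\colon\Sigma^+\to P(M)$ be the induced homomorphism. Choose
$k>2^{|M|}$ with $\mathbb Z/k\mathbb Z\in\pv H$, and let $C=\Sigma^k$. A
\emph{path} from $c$ to $d$ is a word
$(c_0,c_1)(c_1,c_2)\cdots(c_{r-1},c_r)$ over $C\times C$ with $r\ge1$,
$c_0=c$ and $c_r=d$.

Given saturated subsemigroups $I_c\le M$ for $c\in C$, let $L(c,d,m)$ be
the set of paths from $c$ to $d$ such that
\begin{equation}\label{decorated}
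m\in I_{c_0}^1\,\beta(c_1)\,I_{c_1}^1\cdots\beta(c_r)\,I_{c_r}^1 .
\end{equation}
Here $I_c^1$ is $I_c$ together with the identity of $M^I$. These languages
are effectively regular.

Start with every $I_c$ empty. As long as there are $c$ and $m\notin I_c$
such that $L(c,c,m)$ and $\{1\}$ are inseparable, replace $I_c$ by the
least saturated subsemigroup containing $I_c\cup\{m\}$, and recompute the
languages. This process stops. Let $\X^\natural$ consist of
\begin{itemize}
\item the sets $\beta(w)$ with $1\le|w|<2k$;
\item the sets $\beta(c)Y\beta(w)$, where $c\in C$, $|w|<k$,
$\emptyset\ne Y\subseteq M$ and, for some $d\in C$, the languages
$L(c,d,m)$ with $m\in Y$ are inseparable.
\end{itemize}
Here and below, a factor corresponding to an empty word $w$ is omitted.

\smallskip
\emph{Proof of} (1). By hypothesis there is a homomorphism
$\theta\colon\Sigma^+\to V$ with $\beta(w)\subseteq Z(\theta(w))$ for all
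$w$. This takes care of the sets $\beta(w)$.

Since $V\in\LH$, all its idempotents lie in its minimal ideal $J$. By the
choice of $k$, each $c\in C$ factors as $w_1w_2w_3$ with $w_1,w_2$
non-empty and $\beta(w_1w_2)=\beta(w_1)$. Replace $w_2$ by a power whose
image under $\theta$ is idempotent. This yields an element $v_c\in J$ with
$\beta(c)\subseteq Z(v_c)$.

Write $J$ as a Rees matrix semigroup over a group $G\in\pv H$, with
sandwich entries $p_{\ell,i}$, and let $v_c=(i_c,g_c,\ell_c)$. Define
$\gamma\colon(C\times C)^*\to G$ by $\gamma(c,d)=p_{\ell_c,i_d}\,g_d$. For
a path $\xi$ through $c=c_0,\dots,c_r=d$ we have
\[
v_{c_0}v_{c_1}\cdots v_{c_r}=(i_c,\,g_c\gamma(\xi),\,\ell_d).
\]
The set $U_c=\{v\in J\mid v_cv=v_c\}$ is a left zero semigroup. So
$Z(U_c)$ is saturated, by Lemma~\ref{stable}(1).

We claim that $I_c\subseteq Z(U_c)$ for all $c$ at every stage of the
process. Suppose that this holds at some stage, and let $\xi\in L(c,d,m)$.
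By \eqref{decorated}, $m\in Z(v)$ for an element
$v=u_0v_{c_1}u_1\cdots v_{c_r}u_r$ with $u_j\in U_{c_j}\cup\{1\}$.
Therefore
\begin{equation}\label{lift}
m\in Z(v),\qquad v\in J,\qquad v_cv=(i_c,\,g_c\gamma(\xi),\,\ell_d).
\end{equation}
If $L(c,c,m)$ and $\{1\}$ are inseparable, then we can take $d=c$ and
$\gamma(\xi)=1$. This gives $v\in U_c$, and so $m\in Z(U_c)$. Since
$Z(U_c)$ is saturated, the claim holds at the next stage.

Thus \eqref{lift} is valid for the final languages. If the $L(c,d,m)$ with
$m\in Y$ are inseparable, then their images under $\gamma$ share an
element $g$. By \eqref{lift}, $\beta(c)Y$ lies in the fiber over
$(i_c,g_cg,\ell_d)$. So $\beta(c)Y\beta(w)$ lies in a fiber as well.

\smallskip
\emph{Proof of} (2). Here $\Vdash$ refers to $\pv W'$. Partition $K$ into
$\pv V$-languages $K_x\Vdash\beta(x)$ with $x\in\Sigma$. For
$L\subseteq\Sigma^+$, let $[L]$ be its preimage under the resulting
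homomorphism $K^+\to\Sigma^+$. Since $K$ is a code, the map $L\mapsto[L]$
preserves unions, differences, products, unambiguity and codes. For
$w\in\Sigma^+$, the set $[w]$ is a $\pv V$-language by
Lemma~\ref{closure}(1), and $[w]\Vdash\beta(w)$.

Only finitely many families can be formed from $\{1\}$ and the final
languages $L(c,d,m)$. Taking a direct product, we find one homomorphism
$\gamma\colon(C\times C)^*\to G\in\pv H$ such that each of these families
is inseparable as soon as its images under $\gamma$ have a common element.

Consider the deterministic automaton over $C$ with state set $C\times G$
and transitions $(c,g)\cdot d=(d,g\gamma(c,d))$. For states $p=(c,g)$ and
$q=(d,h)$, let $W(p,q)\subseteq C^+\subseteq\Sigma^+$ be the set of words
leading from $p$ to $q$. Put
\[
Y(p,q)=\{m\in M\mid g\inv h\in\gamma(L(c,d,m))\},\qquad I_p=I_c .
\]
For all states $p,q,s$ we have
\begin{equation}\label{compose}
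Y(p,s)\,I_s^1\,Y(s,q)\subseteq Y(p,q),\qquad Y(s,s)\subseteq I_s .
\end{equation}
The first inclusion comes from concatenating paths. The second holds by
the choice of $\gamma$ and because the process has stopped.

Each $[W(p,q)]$ is a $\pv V$-language. Indeed, $C^+\subseteq\Sigma^+$ is
recognized by $\mathbb Z/k\mathbb Z$, so $(K^k)^+=[C^+]$ is a
$\pv V$-language by Lemma~\ref{closure}(2). Over the alphabet $C$, the
language $W(p,q)$ is recognized by the Rees matrix semigroup
$C\times G\times C$ with sandwich entries $\gamma(c,d)$, via
$c\mapsto(c,1,c)$. Now apply Lemma~\ref{closure}(2) to the code $K^k$,
partitioned into the sets $[c]$.

For a set $\Theta$ of states, let
\[
W_\Theta(p,q)=W(p,q)\setminus\bigcup_{s\notin\Theta}W(p,s)W(s,q).
\]
These are the words of $W(p,q)$ whose intermediate states all lie in
$\Theta$. By (F3), $[W_\Theta(p,q)]$ is a $\pv W'$-language. We show by
induction on $|\Theta|$ that $[W_\Theta(p,q)]\Vdash Y(p,q)$ for all $p,q$.

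The set $W_\emptyset(p,q)$ is either empty or a single letter $d\in C$
with $\beta(d)\subseteq Y(p,q)$. For the inductive step, let
$s\notin\Theta$ and $\Theta'=\Theta\cup\{s\}$. Then $D=W_\Theta(s,s)$ is a
prefix code and $D^+=W_{\Theta'}(s,s)$. By induction and \eqref{compose},
$[D]\Vdash I_s$. So Lemma~\ref{aperiodic} gives $[D]^+\Vdash I_s$. Cutting
at the first and last intermediate visits to $s$, we obtain
\[
W_{\Theta'}(p,q)=W_\Theta(p,q)\cup W_\Theta(p,s)\,D^*\,W_\Theta(s,q),
\]
where the product is unambiguous. The step now follows from
\eqref{compose}. In particular, $[W(p,q)]\Vdash Y(p,q)$.

Finally, $K^+$ is the union of the languages $[w]$ with $1\le|w|<2k$ and
the unambiguous products
\[
[c]\,[W(p,q)]\,[w],\qquad c\in C,\quad p=(c,1),\quad q\in C\times G,
\quad |w|<k .
\]
Each such product $L$ is a $\pv V$-language with
$L\Vdash\beta(c)Y(p,q)\beta(w)$. If $L$ is non-empty, then so is $Y(p,q)$,
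and $\beta(c)Y(p,q)\beta(w)\in\X^\natural$ by the choice of $\gamma$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first carry out the inductive step.

\begin{Prop}\label{step}
Let $\pv W=\pv A\malce\pv W$ be effective and let $\pv H$ be as in
Section~3. Put $\pv V=\LH\malce\pv W$ and $\pv W'=\pv A\malce\pv V$. From
an instance $(M,\sharp,\alpha)$ one can compute a family
$\mathcal T\subseteq P(M)$ such that:
\begin{enumerate}
\item $A^+$ is covered by $\mathcal T$;
\item if $V\in\pv V$ and $Z\le V\times M$ is stable with
$\alpha(A)\subseteq Z(V)$, then each member of $\mathcal T$ is contained
in a fiber of $Z$.
\end{enumerate}
Moreover, $\bigcup\mathcal T$ is a $\pv W'$-solution, and so $\pv W'$ is
effective.
\end{Prop}
\begin{proof}
By (F2), the results of Section~3 apply to $\pv V$. Define a new instance
by
\[
\widetilde M=P(P(M)),\qquad
\mathcal B^\sharp=\Bigl(\bigcup\mathcal B\Bigr)^\natural,\qquad
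\tilde\alpha(a)=\{\{\alpha(a)\}\}.
\]
It is computable by Proposition~\ref{key}. Compute a $\pv W$-solution
$\widetilde T\subseteq\widetilde M$ of this instance, and put
$\mathcal T=\bigcup\widetilde T$.

For (1), it suffices by (S1) to show that $L\vdash_{\pv W}\X$ implies that
$L$ is covered by $\X$. We use induction on the derivation. Rules (P1) and
(P2) are clear, since $\pv W\subseteq\pv V$. Rule (P3) follows from
Lemma~\ref{closure}(1). In rule (P4), the code $K$ is covered by
$\bigcup\mathcal B$ by induction, and Proposition~\ref{key}(2) applies.

For (2), we may assume by (F1) and Lemma~\ref{stable}(2) that there is an
onto $\LH$-morphism $\varphi\colon V\to N$ with $N\in\pv W$. Let
$\widetilde Z\subseteq N\times\widetilde M$ consist of the pairs $(n,\X)$
such that each $X\in\X$ is contained in $Z(v)$ for some
$v\in\varphi\inv(n)$. This is a subsemigroup, and
$\tilde\alpha(A)\subseteq\widetilde Z(N)$.

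We claim that $\widetilde Z$ is stable. Let $n$ be aperiodic and let
$\mathcal B\subseteq\widetilde Z(n)$ be basic. The semigroup
$\langle n\rangle$ belongs to $\LH$, and hence so does
$V_0=\varphi\inv\langle n\rangle$ by (F2). Apply Proposition~\ref{key}(1)
to the stable subsemigroup $Z\cap(V_0\times M)$. It shows that each member
of $\mathcal B^\sharp$ lies in a fiber of $Z$ over an element of $V_0$. By
\eqref{flank}, $G_{\mathcal B}\subseteq\widetilde Z(n^\omega)$. Since
$n^\omega$ is a zero of $\langle n\rangle$, it follows that
$G_{\mathcal B}\mathcal B^\sharp G_{\mathcal B}\subseteq
\widetilde Z(n^\omega)$, as claimed. Now (S2) gives
$\widetilde T\subseteq\widetilde Z(N)$, which implies (2).

It remains to consider $T=\bigcup\mathcal T$. Condition (S1) for $\pv W'$
follows from (1). For (S2), let $Z\le N'\times M$ be stable, with
$N'\in\pv W'$ and $\alpha(A)\subseteq Z(N')$. By (F1), $N'$ is a quotient
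of a semigroup having an $\pv A$-morphism to some $V\in\pv V$. Pull $Z$
back along the quotient map and push it forward to $V$. By
Lemma~\ref{stable}, the result is stable, and its projection to $M$ is
still $Z(N')$. So $T\subseteq Z(N')$ by (2).
\end{proof}

By Corollary~\ref{base} and Proposition~\ref{step}, each $\pv W_i$ is
effective, uniformly in the data of Theorem~\ref{main}. It remains to
extract the pointlike sets. Given an onto homomorphism
$\pi\colon A^+\to S$, take the instance
\begin{equation}\label{plinstance}
M=P(S),\qquad B^\sharp=\Bigl\langle\bigcup B\Bigr\rangle,\qquad
\alpha(a)=\{\pi(a)\}.
\end{equation}
An immediate induction shows that $L\vdash X$ implies $\pi(L)\subseteq X$.

For a homomorphism $\eta\colon A^+\to N$, let
\[
Z_\eta=\{(n,X)\mid X\subseteq\pi(\eta\inv(n))\}\le N\times M .
\]
Then $\alpha(A)\subseteq Z_\eta(N)$. If $B\subseteq Z_\eta(n)$ is basic
and $n$ is aperiodic, then
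$B^\sharp\subseteq\pi(\eta\inv\langle n\rangle)$. Together with
\eqref{flank}, this shows that $Z_\eta$ is stable.

For $\pv W_i$, let $\mathcal P$ be a $\pv W_i$-solution of
\eqref{plinstance}. For $\pv V_i$, let
$\mathcal P=\{\bigcup Y\mid Y\in\mathcal T\}$, with $\mathcal T$ as in
Proposition~\ref{step}. The non-empty members of $\mathcal P$ are
pointlike, by (S2) or Proposition~\ref{step}(2) applied to the $Z_\eta$.

Conversely, by (S1) or Proposition~\ref{step}(1), $A^+$ is a finite union
of languages $L_j$, recognized in the pseudovariety concerned, such that
each $\pi(L_j)$ lies in a member of $\mathcal P$. Choose $\eta$ into that
pseudovariety recognizing all the $L_j$. Each set $\eta\inv(n)$ is
contained in some $L_j$. So every pointlike set lies in a member of
$\mathcal P$.

The pointlike sets are therefore exactly the non-empty subsets of members
of the computable family $\mathcal P$. This proves Theorem~\ref{main}.\qed

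\section{Proof of Theorem~\ref{select}}

Let $\pv W=\pv W_n$, which is effective. Let $\mathrm{Rel}(Q)$ be the
semigroup of binary relations on the state set, and let
$\pi\colon A^+\to S\le\mathrm{Rel}(Q)$ be the transition homomorphism.
Call a relation \emph{accepting} if it relates an initial state to a final
state. Take $M=P(S)\times\mathrm{Rel}(Q)$ and
$\alpha(a)=(\{\pi(a)\},\pi(a))$. Define the first coordinate of $B^\sharp$
as in \eqref{plinstance}, and let the second be
\[
\Delta_B=\{(q,q)\mid (q,q)\in R\text{ for all }(X,R)\in B\}.
\]
Compute a $\pv W$-solution $T$. We show that a selector exists if and only
if the following decidable condition holds:
\begin{itemize}
\item[($*$)] if $(X,R)\in T$ and $X$ contains an accepting relation, then
$R$ is accepting.
\end{itemize}

Suppose that $(\eta,\lambda)$ is a selector. We may assume that
$\eta\colon A^+\to N$ is onto. Let $F\subseteq N$ be the image of the set
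of accepted words, and for $s\in N$ put
\[
R_s=\{(\lambda(l,sr),\lambda(ls,r))\mid l,r\in N^I,\ lsr\in F\}.
\]
Then $R_{\eta(a)}\subseteq\pi(a)$ and $R_{ss'}\subseteq R_sR_{s'}$. So
\[
Z=\{(s,(X,R))\mid X\subseteq\pi(\eta\inv(s)),\ R_s\subseteq R\}
\]
is a subsemigroup with $\alpha(A)\subseteq Z(N)$.

To see that $Z$ is stable, let $B\subseteq Z(s)$ be basic with $s$
aperiodic, and put $e=s^\omega$. Suppose that $ler\in F$, and let
$q=\lambda(le,er)$. Then $(q,q)\in R_s$, and so $(q,q)\in\Delta_B$. Also
$(\lambda(l,er),q)$ and $(q,\lambda(le,r))$ belong to $R_e$. Hence
$R_e\subseteq R_e\Delta_BR_e$. With \eqref{flank}, this gives stability in
the second coordinate. The first coordinate is handled as for $Z_\eta$.

By (S2), each $(X,R)\in T$ lies in some $Z(s)$. If $X$ contains an
accepting relation, then $s\in F$. So $R$ contains
$(\lambda(1,s),\lambda(s,1))$ and is accepting. This proves ($*$).

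For the converse, call a choice of runs for the words of $L$
\emph{definable} if the following holds for each state $q$. The pairs
$(u,v)$ such that $uv\in L$ and the chosen run is at $q$ after reading $u$
form a finite union of rectangles $U\times U'$, each side being $\{1\}$ or
a $\pv W$-language. We claim that if $L\vdash(X,R)$ and $(p,p')\in R$,
then $L$ has a definable choice of runs from $p$ to $p'$.

This is clear for (P1). For (P2), intersect with the set
$\{(u,v)\mid uv\in L'\}$, which is a finite union of such rectangles. For
(P3), fix a suitable intermediate state and concatenate the runs. The new
rectangles have the forms $U\times U'L'$ and $LU\times U'$. For (P4) we
have $p=p'$. Partition $K$ according to $K\Vdash B$, choose definable runs
from $p$ to $p$ on each piece, and concatenate them. The new rectangles
come from the sets $K^*U\times U'K^*$. In both of the last two cases,
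unique factorization makes the choice well defined and (F3) makes it
definable. This proves the claim.

Now assume ($*$). By (S1), $A^+$ can be partitioned into finitely many
languages $L_j\vdash(X_j,R_j)$ with $(X_j,R_j)\in T$. If $L_j$ contains an
accepted word, then $X_j\supseteq\pi(L_j)$ contains an accepting relation,
so $R_j$ is accepting. By the claim, every word of $L_j$ is then accepted,
and $L_j$ has a definable choice of accepting runs. A homomorphism into a
member of $\pv W$ recognizing all the $L_j$ and all the sides of the
rectangles yields a selector. This proves Theorem~\ref{select}.\qed

\section{An application to Mal'cev products}

Henckell~\cite{HenckellIdem} related idempotent pointlike sets to
idempotents in the semigroup of pointlike sets. We use his idea in the
following form.

\begin{Lemma}\label{idem}
Suppose that $\pv A\malce\pv W=\pv W$. Then $S\in\pv U\malce\pv W$ if and
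only if every $\pv W$-pointlike set $X\subseteq S$ with $X^2=X$ belongs to
$\pv U$.
\end{Lemma}
\begin{proof}
Let $\pi\colon A^+\to S$ be onto. By (F1), $S\in\pv U\malce\pv W$ if and
only if there is an onto homomorphism $\eta\colon A^+\to N\in\pv W$ with
$\pi(\eta\inv(e))\in\pv U$ for all idempotents $e$. If
$X=X^2\subseteq\pi(\eta\inv(n))$, then
$X\subseteq\pi(\eta\inv(n^\omega))$. So the condition is necessary.

Conversely, choose an onto $\eta\colon A^+\to N\in\pv W$ such that every
set $\pi(\eta\inv(n))$ is pointlike. Let $j=|S|$, and put
$L_e=(\eta\inv(e))^j$ for each idempotent $e$. The powers of the
subsemigroup $\pi(\eta\inv(e))$ form a descending chain. So $\pi(L_e)$ is
a pointlike set equal to its square, and it belongs to $\pv U$.

By (F3), some $\eta'$ onto a member of $\pv W$ refines $\eta$ and
recognizes all the $L_e$. Let $\eta'(w)$ be idempotent and put
$e=\eta(w)$. Since $w^j\in L_e$, the whole preimage of $\eta'(w)$ lies in
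$L_e$. Its image under $\pi$ therefore belongs to $\pv U$.
\end{proof}

Combining Lemma~\ref{idem} with Theorem~\ref{main} gives our last result.

\begin{Thm}
If $\pv U$ has decidable membership, then so does $\pv U\malce\pv K_n$ for
every $n\ge0$.
\end{Thm}

\end{document}
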